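\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qtn}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{span}

\begin{document}
\title{The number of lattice polytopes of a given volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in every dimension $d\geq2$, the logarithm of the number of lattice polytopes of volume $V$, counted up to unimodular equivalence, is asymptotic to a constant multiple of $V^{(d-1)/(d+1)}$. Only the order of magnitude was known in this problem of Arnold. We also show that Andrews' bound on the number of vertices of a lattice polytope has an asymptotically sharp constant, which extends a planar theorem of B\'ar\'any and Tokushige to all dimensions.
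\end{abstract}
\maketitle

\section{Introduction}

This paper is about how many lattice polytopes have a given volume, and how many vertices they can have. A \emph{lattice polytope} is here a $d$-dimensional polytope with vertices in $\Z^d$, where $d\geq2$. David, Pournin, and Rakotonarivo \cite{DPR} organize these polytopes into a connected graph $\Lambda(d)$, in which two polytopes are adjacent when their vertex sets differ by one point. They obtain finite portions of this graph by confining the polytopes to a hypercube, and they suggest constraining the volume in its Euclidean analogue.

For lattice polytopes, volume is the intrinsic constraint. The affine maps that preserve $\Z^d$ are automorphisms of $\Lambda(d)$ and, up to these maps, finitely many lattice polytopes have volume at most $V$. We will measure how large this finite part of the graph is and how far it extends from the simplices. The latter amounts to counting vertices. Indeed, some vertex can be deleted from any polytope other than a simplex \cite{DPR}, so a polytope with $m$ vertices is at distance $m-d-1$ from the nearest simplex.

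\begin{defn}
Two lattice polytopes are \emph{equivalent} if an affine map that preserves $\Z^d$ sends one to the other. We denote by $N_d(V)$ the number of equivalence classes of volume at most $V$, and by $N_d^=(V)$ the number of classes of volume exactly $V$. The largest number of vertices of a lattice polytope of volume at most $V$ is denoted by $M_d(V)$.
\end{defn}

Whenever the volume is prescribed exactly, $V$ is understood to be a multiple of $1/d!$. Throughout, $\alpha=(d-1)/(d+1)$. It is known that, for fixed $d$,
\begin{equation}\label{known}
M_d(V)=\Theta(V^\alpha)\quad\mbox{and}\quad\log N_d(V)=\Theta(V^\alpha).
\end{equation}
The upper bound on $M_d(V)$ is Andrews' theorem \cite{And}; see \cite{Dil} for a recent proof and \cite{BL} for matching examples. The study of $N_d(V)$ was started by Arnold \cite{Arn} in 1980. His upper bound in the plane, and that of Konyagin and Sevastyanov \cite{KS} in higher dimensions, had an extra logarithmic factor. It was removed by B\'ar\'any and Pach \cite{BP} when $d=2$, and by B\'ar\'any and Vershik \cite{BV} in general. The lower bound is proven in \cite{B12}, and B\'ar\'any and Yuan \cite{BY} extended it to $N_d^=(V)$. We refer to \cite{B08} for a survey. Our first main result replaces these bounds with an asymptotic equivalent.

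\begin{thm}\label{main1}
For every $d\geq2$, there is a positive constant $c_d$ such that
$$
\lim_{V\to\infty}\frac{\log N_d(V)}{V^\alpha}=\lim_{V\to\infty}\frac{\log N^=_d(V)}{V^\alpha}=c_d.
$$
\end{thm}

Estimates of this precision are known for the lattice polygons in a large square \cite{B95,Ver} and for lattice zonotopes in a cone or a hypercube \cite{BBL,Buf}. In those problems, a container fixes the position of the polytopes with respect to the lattice. There is no container in Arnold's problem, and this matters. B\'ar\'any and Tokushige \cite{BT} proved that the least area of a lattice $m$-gon is asymptotic to a multiple of $m^3$, and they found that the optimal polygons are very elongated: their lattice width has order $V^{1/3}$ rather than $V^{1/2}$. Their proof describes a polygon by its edge vectors, which can be chosen freely provided they sum to zero. Lattice polytopes admit no such description when $d\geq3$. Our second main result extends their theorem nonetheless.

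\begin{thm}\label{main2}
For every $d\geq2$, the ratio $M_d(V)/V^\alpha$ converges to a positive constant $a_d$. The least volume of a lattice polytope with $m$ vertices is asymptotic to $(m/a_d)^{(d+1)/(d-1)}$.
\end{thm}

Both theorems follow from a single statement. Call $f_0(P)$ the number of vertices of $P$. Given $\beta\geq0$, let $Z(V)$ be the sum of $e^{\beta f_0(P)}$ over the classes of volume at most $V$, and let $Z^=(V)$ be the same sum over the classes of volume exactly $V$.

\begin{thm}\label{main3}
For every $d\geq2$ and $\beta\geq0$, the ratios $V^{-\alpha}\log Z(V)$ and $V^{-\alpha}\log Z^=(V)$ converge to the same finite limit.
\end{thm}

In Section \ref{S2}, we make the polytopes round and let the lattice degenerate instead. We show that the polytopes of lattice width $o(V^{1/(d+1)})$ are negligible, and we record the directions in which the width has order $V^{1/(d+1)}$ in a discrete group, the \emph{type}. Section \ref{S3} proves, by means of Ratner's theorem \cite{Rat}, that the type alone determines how the lattice looks near a typical boundary point of a polytope. Section \ref{S4} shows that atypical points can be ignored. In Section \ref{S5}, we glue small pieces of boundary into many polytopes of any prescribed large volume. In Section \ref{S6}, we cut arbitrary polytopes into such pieces, which completes the proofs. The constants come from a variational problem that we do not solve; it is discussed in Section \ref{S7}.

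Several ideas are borrowed. Polytopes are encoded by their facets as in \cite{And,BV}. Lattices are viewed at a small angular scale through homogeneous dynamics, as done for a fixed lattice by Marklof and Str\"ombergsson \cite{MS}. The cutting and gluing is modeled on the variational principle of Cohn, Kenyon, and Propp \cite{CKP} for tilings.

\section{The type of a sequence of lattices}\label{S2}

From now on, $d$ and $\beta$ are fixed and $n=d-1$. The \emph{scale} of a lattice $L\subset\R^d$ is the number $\delta$ such that $L$ has covolume $\delta^{d+1}$. If that covolume is $1/V$, then $V^\alpha=\delta^{-n}$. An \emph{$L$-polytope} is a $d$-dimensional polytope with vertices in $L$. We will consider sequences of lattices whose scale goes to $0$, and omit the index. Implicit constants, and positive constants $c$ and $C$, may depend on $d$, $\beta$, and the sequence.

We use the following standard facts \cite{Cas}. A lattice with successive minima $\lambda_1\leq\dots\leq\lambda_d$ has covolume of order $\prod\lambda_i$, and has $O(\prod(1+r/\lambda_i))$ points in a ball of radius $r$. It has a \emph{reduced} basis $b^1,\dots,b^d$, for which $|\sum k_ib^i|$ has order $\max|k_i|\lambda_i$. Finally, $\lambda_d(L)\lambda_1(L^*)$ has order $1$, where $L^*$ is the dual lattice.

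If a fixed ball contains an $L$-polytope, then $\lambda_d(L)=O(1)$ and the ball contains $O(\delta^{-d-1})$ points of $L$. An affine map is determined by the images of $d+1$ affinely independent points. Hence,
\begin{equation}\label{mult}
\mbox{each class has at most $\delta^{-O(1)}$ representatives in a fixed ball.}
\end{equation}

Let $B$ be a large enough ball centered at the origin, depending only on $d$. Denote by $\mathcal P(L)$ the set of the $L$-polytopes of volume at most $1$ contained in $B$, and by $Z[L]$ the sum of $e^{\beta f_0(P)}$ over $\mathcal P(L)$. A single lattice accounts for all of $Z(V)$, up to a polynomial factor.

\begin{lem}\label{normal}
For every $V\geq2$, there is a lattice $L$ of covolume $1/V$ such that $Z(V)\leq V^{O(1)}Z[L]$.
\end{lem}
\begin{proof}
Consider a lattice polytope $P$ of volume at most $V$ with a vertex at the origin. By John's theorem, there is a matrix $T$ with $|\det T|=1/V$ such that $TP$ has diameter $O(1)$. The lattice $T\Z^d$ then has a basis of vectors of length $O(1)$. Replacing $P$ by an equivalent polytope, we can assume that these are the columns of $T$. Thus $\|T\|=O(1)$ and $\|T^{-1}\|=O(V)$.

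The matrices with these bounds and with $|\det T|=1/V$ contain a $(c/V)$-net of size $V^{O(1)}$. If $c$ is small, some $T'$ in the net satisfies $\|T'T^{-1}\|\leq2$, and $T'P$ belongs to $\mathcal P(T'\Z^d)$. The pigeonhole principle concludes.
\end{proof}

We now discard the lattices that are too degenerate.

\begin{lem}\label{thin}
If $\delta\to0$ and $\delta\lambda_1(L^*)\to0$, then $Z[L]\leq\exp(o(\delta^{-n}))$.
\end{lem}
\begin{proof}
Put $V=\delta^{-d-1}$. Let $w$ be a shortest non-zero vector of $L^*$ and $\ell=|w|$. We can assume that $\mathcal P(L)$ is non-empty, so that $\ell\geq c$. The points of $L\cap B$ lie in $O(\ell)$ layers orthogonal to $w$, and $L\cap w^\perp$ has covolume $\ell/V$.

Assume that $d\geq3$. The dual of $L\cap w^\perp$ is the projection of $L^*$ on $w^\perp$, whose non-zero vectors have length at least $\ell/2$. Hence $L\cap w^\perp$ has a basis of vectors of length $O(1)$. The vertices of a polytope $P\in\mathcal P(L)$ in a given layer, if any, are the vertices of a polytope $F$. Taking iterated pyramids, we make $F$ a face of an $n$-dimensional polytope of diameter $O(1)$ with vertices in that layer. Its volume relative to $L\cap w^\perp$ is $O(V/\ell)$. By (\ref{known}) in dimension $n$ and the argument for (\ref{mult}), both $f_0(F)$ and the logarithm of the number of possibilities for $F$ are $O((V/\ell)^{(d-2)/d})$. Summing over the layers,
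$$
\log Z[L]\leq C\ell(V/\ell)^{(d-2)/d}=C(\delta\ell)^{2/d}\delta^{-n}.
$$

Now assume that $d=2$. A polygon in $\mathcal P(L)$ has $O(\ell)$ vertices and is determined, up to $O(V)$ translations, by the set of its edge vectors $x$. These satisfy $\sum|x|=O(1)$ and $\sum|w\cdot x|=O(\ell)$, and at most two of them are orthogonal to $w$. Put $t=\log(V/\ell^3)=-3\log(\delta\ell)$, which goes to infinity. The number of possible sets of edge vectors not orthogonal to $w$ is at most
$$
e^{C\ell t}\prod_{x\in L,\ w\cdot x\neq0}\bigl(1+e^{-\ell|x|-t|w\cdot x|}\bigr)\leq\exp\bigl(C\ell t+Ce^{-t}V/\ell^2\bigr).
$$
Hence $\log Z[L]=O(\ell t+\log V)=o(1/\delta)$.
\end{proof}

The remaining sequences are sorted as follows.

\begin{defn}
Let $G$ be a discrete subgroup of $\R^d$ of rank $j\leq n$, possibly trivial. A sequence of lattices $L$ with $\delta\to0$ has \emph{type} $G$ if the following hold for $M=\delta L^*$. There are $j$ vectors of $M$ that converge to a basis of $G$ and, if $M^0$ is the group they generate, the least length of a vector of $M\setminus M^0$ goes to infinity.
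\end{defn}

Note that $M$ has covolume $1/\delta$. If $\lambda_1(M)$ is bounded away from $0$, then some subsequence has a type. Indeed, along a subsequence, each vector of a reduced basis of $M$ either converges or goes to infinity, and they cannot all converge.

\section{The distribution of the local lattices}\label{S3}

In this section and the next, we fix a sequence of lattices of type $G$. We call \emph{charts} the $2d$ facets of $[-1,1]^d$, and use them to parametrize normal directions. Everything is described for the chart made of the points $(p,1)$ with $p\in[-1,1]^n$. The other charts are treated in the same way, after a fixed signed permutation of the coordinates. We write $x=(x',x_d)$, and $h_K(p)$ stands for the support function of $K$ at $(p,1)$.

Identify a point $(a,b)$ of $\R^n\times\R$ with the affine function $q\mapsto a\cdot q+b$. If $P$ is an $L$-polytope, then $q\mapsto\delta^{-2}h_P(p+\delta q)$ is a maximum of functions from the \emph{local lattice}
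$$
L_p=\{(x'/\delta,\ (x'\cdot p+x_d)/\delta^2):x\in L\}.
$$
This lattice belongs to the space $\mathcal X$ of the lattices of covolume $1$, and
\begin{equation}\label{dual}
L_p^*=\{(\gamma'-\gamma_dp,\ \delta\gamma_d):\gamma\in M\}.
\end{equation}

The maps $u_q(a,b)=(a,b+a\cdot q)$ form a unipotent group $U$, and $L_{p+\delta q}=u_qL_p$. For $X\in\mathcal X$, denote $\Sigma(X)=X^*\cap(\R^n\times\{0\})$. This group is constant along the orbits of $U$.

Let $\Sigma$ be a discrete subgroup of $\R^n\times\{0\}$ of rank $j$. The lattices $X\in\mathcal X$ such that $X^*\cap\lin\Sigma=\Sigma$ form a closed orbit of
$$
H_\Sigma=\{g\in\mathrm{SL}_d(\R):(g-I)\R^d\subset\Sigma^\perp\}\cong\mathrm{SL}_{d-j}(\R)\ltimes\R^{j(d-j)},
$$
with stabilizer $\mathrm{SL}_{d-j}(\Z)\ltimes\Z^{j(d-j)}$. Call $m_\Sigma$ the $H_\Sigma$-invariant probability measure on this orbit. Observe that $\Sigma(X)=\Sigma$ for $m_\Sigma$-almost every $X$. This is clear if $j=n$. If $j<n$, it holds because the dual action of $H_\Sigma$ is transitive outside $\lin\Sigma$.

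\begin{lem}\label{erg}
The ergodic $U$-invariant probability measures on $\mathcal X$ are exactly the measures $m_\Sigma$. Moreover, $m_\Sigma$ is the only $U$-invariant probability measure for which $\Sigma(X)=\Sigma$ almost surely.
\end{lem}
\begin{proof}
Let $\mu$ be ergodic. By Ratner's theorem \cite{Rat}, there is a closed subgroup $H$ of $\mathrm{SL}_d(\R)$ containing $U$ such that $\mu$ is $H$-invariant and carried by one orbit $HX$. We choose $X$ so that $UX$ is dense in the support of $\mu$, and call $\Delta$ its stabilizer in $H$.

The group $U$ consists of all the transvections in the direction $e_d$. Hence $H$ contains all the transvections whose direction lies in $He_d$. Let $E$ be the span of $He_d$. Consider the elementary matrices in a basis of $\R^d$ that begins with a basis of $E$ taken from $He_d$. They show that $H$ contains every $g\in\mathrm{SL}_d(\R)$ such that $(g-I)\R^d\subset E$.

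We claim that $E$ is spanned by vectors of $X$, and follow Furstenberg's proof of the Borel density theorem \cite{Fur}. Let $F$ be a non-zero $\Delta$-invariant subspace of $\mathbb C^d$. The map $hX\mapsto hF$ sends $\mu$ to an $H$-invariant probability measure on a Grassmannian, whose support contains $F$. Every orbit of a one-parameter unipotent group in a Grassmannian converges to a fixed point. By Poincar\'e recurrence, $F$ is therefore invariant under the above transvections, which forces $He_d\subset F$. Thus $E\otimes\mathbb C$ is the smallest non-zero $\Delta$-invariant subspace. In a basis of $X$, the group $\Delta$ consists of integer matrices. So $E\otimes\mathbb C$ is stable under all the automorphisms of $\mathbb C$, which proves the claim.

It follows that $\Sigma=X^*\cap E^\perp$ spans $E^\perp$ and that $H_\Sigma\subset H$. The closed orbit $H_\Sigma X$ contains $UX$, hence the support of $\mu$, and $\mu=m_\Sigma$. The second assertion now follows by ergodic decomposition, and it implies that each $m_\Sigma$ is ergodic.
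\end{proof}

For almost every $p$, the vector $(p,1)$ is outside $\lin G$. The group
$$
\Sigma_p=\{(\gamma'-\gamma_dp,0):\gamma\in G\}
$$
is then discrete and has the same rank as $G$. We write $m_p$ for $m_{\Sigma_p}$. The point of the next theorem is that the limit depends on the sequence only through $G$.

\begin{thm}\label{equi}
Let $D$ be a cube in $\R^n$. The image of the Lebesgue measure on $D$ by $p\mapsto(p,L_p)$ converges weakly to $dp\,dm_p(X)$.
\end{thm}
\begin{proof}
Fix $R,\eps>0$. We first show that the points $p\in D$ such that
\begin{equation}\label{slab}
|\gamma'-\gamma_dp|\leq R\quad\mbox{and}\quad\delta|\gamma_d|\leq\eps\quad\mbox{for some }\gamma\in M\setminus M^0
\end{equation}
form a set of measure at most $CR^n\eps+o(1)$. The length of such a $\gamma$ goes to infinity uniformly. Hence $|\gamma|\leq C|\gamma_d|\leq C\eps/\delta$, and $p$ is within $CR/|\gamma|$ of $\gamma'/\gamma_d$. Let $\Pi$ be the span of the first $n$ vectors of a reduced basis of $M$. If $\gamma\in\Pi$, then $(p,1)$ is within $o(1)$ of $\Pi$, which confines $p$ to a set of measure $o(1)$. The vectors of $M\setminus\Pi$ have length at least $c\lambda_d(M)$ so, for every $r>0$, there are $O(\delta r^d)$ of them of length at most $r$. Summing $(CR/|\gamma|)^n$ over those of length at most $C\eps/\delta$ gives $O(R^n\eps)$, as desired.

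When $(p,1)$ stays away from $\lin G$, the vectors (\ref{dual}) that arise from $M^0$ converge to $\Sigma_p$, uniformly in $p$. Together with the above estimate, this shows that $L_p^*$ has no very short non-zero vector, except for $p$ in a set of small measure. By Mahler's criterion, our measures are tight.

Consider a limit $dp\,d\mu_p(X)$. Since $u_qL_p=L_{p+\delta q}$, almost every $\mu_p$ is $U$-invariant. By the convergence just noted, $\Sigma_p\subset X^*$ almost surely. Now consider the event that $X^*$ contains a vector $\xi$ with $|\xi'|<R$ and $|\xi_d|<\eps$, at distance more than $1/R$ from $\Sigma_p$. This event is open among the pairs such that $(p,1)\notin\lin G$. For $X=L_p$, it implies (\ref{slab}) outside a set of measure $o(1)$. Its limit measure is thus at most $CR^n\eps$. Letting $\eps\to0$ and then $R\to\infty$ shows that $\Sigma(X)=\Sigma_p$ almost surely. By Lemma \ref{erg}, $\mu_p=m_p$ for almost every $p$.
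\end{proof}

\section{Negligible families of facets}\label{S4}

Theorem \ref{equi} says nothing about sets of directions of small measure. The purpose of this section is to show that they contribute little.

The \emph{area vector} $y(F)$ of a facet $F$ of $P\in\mathcal P(L)$ is its outer normal of length $n!\,\delta^{-n}\vol_n(F)$. It belongs to the lattice $Y=\delta M=\delta^2L^*$, of covolume $\delta^n$. More precisely, $y(F)=v(F)y_0(F)$, where $y_0(F)$ is primitive in $Y$ and $v(F)/n!$ is the volume of $F$ relative to the lattice of its hyperplane. By Minkowski's uniqueness theorem \cite{Sch}, the area vectors determine $P$ up to translation. As $P\subset B$ and $\lambda_1(M)\geq c$, we have, for all $r>0$,
\begin{equation}\label{area}
\sum_F|y(F)|\leq C\delta^{-n}\quad\mbox{and}\quad\#\{y\in Y:0<|y|\leq r\}\leq C\delta^{-n}(r^n+r^d).
\end{equation}

\begin{lem}\label{few}
For every $\zeta>0$, there is $\eta>0$ such that the following holds when $\delta$ is small. Consider all the families of at most $\eta\delta^{-n}$ facets of a polytope from $\mathcal P(L)$. Each family contains at most $\zeta\delta^{-n}$ vertices, and these families give rise to at most $\exp(\zeta\delta^{-n})$ sets of area vectors.
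\end{lem}
\begin{proof}
By Andrews' theorem, a facet $F$ has $O(v(F)^{(n-1)/(n+1)})$ vertices. By H\"older's inequality, the number of vertices in a family is at most
$$
C\Bigl(\sum|y(F)|\Bigr)^{(n-1)/(n+1)}\Bigl(\sum|y_0(F)|^{-(n-1)/2}\Bigr)^{2/(n+1)}.
$$
The vectors $y_0(F)$ are distinct. If $\eta\leq1$, then by (\ref{area}) the $i$-th shortest has length at least $c\delta i^{1/n}$. The above bound is therefore $O(\eta^{1/n}\delta^{-n})$.

For any $t,\tau>0$, the number of sets of area vectors is at most
$$
e^{(Ct+\tau\eta)\delta^{-n}}\prod_{y\in Y\setminus\{0\}}\bigl(1+e^{-\tau-t|y|}\bigr)\leq\exp\bigl((Ct+\tau\eta+C_te^{-\tau})\delta^{-n}\bigr).
$$
It suffices to take $t$ small, then $\tau$ large, then $\eta$ small.
\end{proof}

The next lemma gives two conditions under which a family is that small.

\begin{lem}\label{small}
For every $\zeta>0$, there is $\eta>0$ such that the following holds when $\delta$ is small. A family of facets of $P\in\mathcal P(L)$ has at most $\zeta\delta^{-n}$ members if either
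\begin{enumerate}
\item[(i)] their total area is at most $\eta$, or
\item[(ii)] their outer normals are of the form $(p,1)$, with $p$ in a set $E\subset[-1,1]^n$ whose $\delta$-neighborhood has measure at most $\eta$.
\end{enumerate}
\end{lem}
\begin{proof}
By (\ref{area}), we can fix $r$ so large that all but $\zeta\delta^{-n}/2$ facets of $P$ satisfy $1/r\leq|y(F)|\leq r$. We only count these facets. In case (i), there are $O(r\eta\delta^{-n})$ of them. In case (ii), denote $p_y=y'/y_d$.

First assume that $G$ has rank less than $n$. Pick non-negative, continuous, compactly supported functions $\chi$ on $\R^n$ and $\psi$ on $(0,\infty)$, equal to $1$ on the unit ball and on $[1/(dr),r]$, respectively. For $X\in\mathcal X$, let $\Phi(X)$ be the sum of $\chi(\xi'/\xi_d)\psi(\xi_d)$ over the vectors $\xi\in X^*$ with $\xi_d>0$. The function $\Phi$ is continuous and, by (\ref{dual}),
$$
\Phi(L_p)=\sum_{y\in Y,\ y_d>0}\chi\bigl((p_y-p)/\delta\bigr)\psi(y_d).
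$$
As $\lambda_n(M)\to\infty$, we have $\lambda_d(Y)\to0$. By Riemann sums, the mean of $\Phi(L_p)$ over $[-2,2]^n$ converges to $\int\chi\cdot\int t^n\psi(t)\,dt$.

This is also the integral of $\Phi$ with respect to each $m_p$. Indeed, $X^*/\Sigma_p$ is then a random lattice of dimension at least $2$, to which Siegel's mean value formula \cite{Sie} applies: its non-zero points have mean density the inverse of its covolume. Each of these points lifts to a uniformly distributed coset of $\Sigma_p$. So $X^*\setminus\Sigma_p$ has mean density $1$.

By Theorem \ref{equi}, the non-negative functions $p\mapsto\Phi(L_p)$ converge in distribution, and we have shown that their means converge to the mean of the limit. They are therefore uniformly integrable. Each facet we count contributes at least $c\delta^n$ to the integral of $\Phi(L_p)$ over the $\delta$-neighborhood of $E$, and the result follows.

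Now assume that $G$ has rank $n$, and let $\Pi=\lin M^0$. The facets whose normal is in $\Pi$ correspond to facets of the orthogonal projection of $P/\delta$ on $\Pi$. This projection has diameter $O(1/\delta)$. Its vertices belong to the dual of $M\cap\Pi$, whose successive minima have order $1$. Comparing areas, it has $O(\delta^{1-n})$ facets.

The other area vectors lie in $O(r)$ layers of $Y$ parallel to $\Pi$, at distance at least $c$ from $\Pi$. Two of them in the same layer whose points $p_y$ are within $2\delta$ are themselves within $O_r(\delta)$. As $\lambda_1(Y)\geq c\delta$, a ball of radius $\delta$ contains $O_r(1)$ of the points $p_y$. Since $E$ is covered by $O(\eta\delta^{-n})$ such balls, the lemma is proven.
\end{proof}

\section{Gluing patches into polytopes}\label{S5}

In this section, we define a local entropy and bound it in terms of
$$
s=\liminf_{V\to\infty}V^{-\alpha}\log Z^=(V).
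$$
Note that $s$ is non-negative, since there is a simplex of each volume, and finite by (\ref{known}). Denote $C_R=[-R,R]^n$, and let $|\cdot|$ stand for the measure of subsets of $\R^n$.

\begin{defn}
Consider $X\in\mathcal X$, a positive definite matrix $A$, a positive integer $R$, and $\eps>0$. Let $S$ be a finite non-empty subset of $X$ in convex position, so that $h_S$ is the maximum of the affine functions in $S$. We call $S$ a \emph{patch} if each of its elements attains this maximum somewhere in $C_R$ and if, for some quadratic polynomial $Q$ with Hessian $A$,
$$
h_S\leq Q\mbox{ on }\R^n\quad\mbox{and}\quad h_S\geq Q-\eps R^2\mbox{ on }C_R.
$$
The \emph{trace} of $S$ is the set of the normals and areas of the $n$-dimensional faces of $\conv S$ with an outer normal $(q,1)$, where $q\in C_R$. We denote by $W_A(X,R,\eps)$ the sum, over all traces, of the largest value of $e^{\beta\#S}$ among the patches with that trace.
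\end{defn}

For $x\in S$, the polynomial $Q-x$ is non-negative, and at most $\eps R^2$ somewhere in $C_R$. Hence the coefficients of $Q-x$, and the diameter of $S$, are bounded in terms of $A$, $R$, and $\eps$. Translating $S$ by a vector of $X$ gives a patch with the same trace, so $W_A$ is finite. It is a Borel function of $X$, as it is defined by countably many semialgebraic conditions on a basis. The following lemma is a substitute for continuity.

\begin{lem}\label{stable}
Fix $A$, $\eps<\eps'$, and $q\in\R^n$, and put $k=\lceil|q|\rceil$. For every large enough $R$, there is a neighborhood $\mathcal O$ of the identity in $\mathrm{SL}_d(\R)$ such that, for all $X\in\mathcal X$ and $g\in\mathcal O$, both $W_A(u_qX,R+k,\eps')$ and $W_A(gX,R+1,\eps')$ are at least $W_A(X,R,\eps)$.
\end{lem}
\begin{proof}
Choose a largest patch $S$ for each trace, translated so that $0\in S$. Then $S$ and the coefficients of $Q$ are bounded independently of $X$. For $x\in S$, the function $\sqrt{Q-x}$ is Lipschitz with a constant that depends only on $A$. Hence $Q-h_S\leq(\sqrt\eps R+O(1))^2$ on $C_{R+2k+1}$. For large $R$, this shows that $u_qS$ is a patch with parameters $R+k$ and $\eps'$. It also shows that, for $g$ close to the identity, $gS$ is a patch with parameters $R+1$ and $\eps'$, with respect to $Q+1$. In both cases, the normals $(q',1)$ with $q'\in C_R$ are sent into the cone over the larger cube, so the new trace determines the old one.
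\end{proof}

Fix $\kappa,\eps>0$ such that $\theta=4\sqrt{\eps/\kappa}$ is less than $1$, and fix a type $G$. By Lemma \ref{stable}, the function
$$
X\mapsto\sup_{0<\eps'<\eps}\ \limsup_{R\to\infty}\frac{\log^+W_A(X,R,\eps')}{|C_R|}
$$
is $U$-invariant. By Lemma \ref{erg}, it is $m_p$-almost surely equal to a constant $\sigma_A(p)\in[0,\infty]$, which is a measurable function of $p$.

A \emph{model} is a convex body $K$ together with finitely many disjoint open subsets $D_i$ of the interiors of the charts, such that $h_K$ agrees on $D_i$ with a quadratic polynomial whose Hessian $A_i$ has eigenvalues at least $\kappa$. Its \emph{entropy} is
$$
I=\sum_i\int_{D_i}\sigma_{A_i}(p)\,dp.
$$

We will use the following observation twice. For a point $x$, the vectors $u$ such that $x\cdot u$ exceeds the support function of $K$ form a convex cone. Therefore:
\begin{itemize}
\item[$(*)$] if $x>h_K$ at some point of a cube contained in a chart, and $x\leq h_K$ on the boundary of that cube, then $x\leq h_K$ outside the cube, in every chart.
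\end{itemize}

\begin{lem}\label{glue}
Consider a model, a number $I'<I$, and a sequence of lattices of type $G$. For small $\delta$, there is a family of finite sets $S\subset L$, all contained in an $o(1)$-neighborhood of $K$, such that
$$
\sum_Se^{\beta\#S}\geq\exp\bigl((1+\theta)^{-n}I'\delta^{-n}\bigr).
$$
Moreover, if $T$ is a finite set with $h_T\leq h_K$ on every $D_i$, then all the points of $S$ are vertices of $\conv(S\cup T)$, and $S$ can be recovered from this polytope without knowing $T$.
\end{lem}
\begin{proof}
We first pack cubes in one of the sets $D=D_i$, with $A=A_i$, by a covering argument in the style of Ornstein and Weiss \cite{OW}. Take $t$ large and then $\eta$ small. By Lusin's theorem, there is a continuous $\tau:\R^n\to[0,t]$ that agrees with $\min(\sigma_A,t)$ on $D$, outside a set of measure less than $\eta$. Say that $R$ is \emph{good} for $(p,X)$ if
$$
\log^+W_A(X,R,\eps)>(\tau(p)-\eta)|C_R|
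$$
and every affine function is within $\eps R^2/2$ on $C_{2R}$ of an element of $X$.

Let $\mathcal O_R$ be the interior of the set of the pairs for which $R$ is good. By Lemma \ref{stable}, almost every pair with $\tau(p)\leq\sigma_A(p)$ belongs to infinitely many $\mathcal O_R$. Fix $m>5^n|D|/\eta$. We can choose finite intervals $J_1,\dots,J_m$, each starting at an arbitrarily large multiple of the end of the previous one, so that the open set $\bigcap_k\bigcup_{R\in J_k}\mathcal O_R$ has measure more than $|D|-2\eta$ over $D$. By Theorem \ref{equi}, for small $\delta$, there is a set $E\subset D$ of measure at least $|D|-3\eta$ with the following property. For each $p\in E$ and each $k$, some $R\in J_k$ is good for $(p,L_p)$, and the \emph{enlarged cube} $p+\delta C_{(1+\theta)R}$ is contained in $D$.

We select disjoint enlarged cubes, for $k=m$ down to $k=1$. At step $k$, consider the points of $E$ whose $k$-th cube misses the cubes selected so far. Since the latter are much larger, the other points of $E$ have measure at most $1+\eta$ times the selected volume. Vitali's covering lemma provides disjoint new cubes whose volume is at least $5^{-n}$ times the measure of the considered points. By the choice of $m$, that measure is less than $\eta$ at some step. Hence the selected cubes cover $D$ up to measure $O(\eta)$. Doing this in every $D_i$, and taking $t$ large and $\eta$ small enough, we obtain centers $p$ and radii $R=O(1)$ such that
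\begin{equation}\label{packed}
\sum\log^+W_A(L_p,R,\eps)\geq(1+\theta)^{-n}I'\delta^{-n}.
\end{equation}
We drop the cubes that admit no patch.

In each cube, and for each trace, fix a largest patch, with polynomial $Q$. Let $Q_K$ be the polynomial that agrees with $\delta^{-2}h_K(p+\delta q)$ on $C_{(1+\theta)R}$. As $R$ is good, we can translate the patch by a vector of $L_p$ so that
$$
\tfrac32\eps R^2\leq Q-Q_K\leq\tfrac52\eps R^2\quad\mbox{on }C_{2R}.
$$
The maximum of the patch then exceeds $Q_K$ on $C_R$. For $x$ in the patch, the minimizer of $Q-x$ is within $\sqrt{2\eps/\kappa}\,R$ of $C_R$, and $Q-x>\frac52\eps R^2$ at distance more than $\sqrt{5\eps/\kappa}\,R$ from this minimizer. So $x<Q_K$ on the boundary of $C_{(1+\theta)R}$. By $(*)$, the corresponding point of $L$ exceeds $h_K$ only in the enlarged cube, and it does so by $O(\delta^2)$. In particular, it is within $o(1)$ of $K$.

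Let $S$ be the subset of $L$ obtained by choosing one of these patches in each cube. For a direction in $p+\delta C_R$, the face of $\conv(S\cup T)$ in that direction is a face of the convex hull of the patch chosen at $p$. The patch is the union of the vertex sets of these faces. Together with (\ref{packed}), this proves the lemma.
\end{proof}

We now use the freedom in $T$ to reach any prescribed volume.

\begin{thm}\label{lower}
For every type and every model, $I\leq(1+\theta)^n\,s\,\vol(K)^\alpha$.
\end{thm}
\begin{proof}
We first build lattices of type $G$ at every small scale. Extend a basis $\gamma^1,\dots,\gamma^j$ of $G$ to a basis $\gamma^1,\dots,\gamma^d$ of $\R^d$ of determinant $1$. Multiply the last $d-j$ vectors by $\delta^{-1/(d-j)}$, call $M$ the resulting lattice, and put $L=\delta M^*$. In the coordinates $z_i=\gamma^i\cdot x$, the lattice $L$ is a product $\prod\ell_i\Z$, where every $\ell_i$ goes to $0$. We call the $z_d$-axis vertical.

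We can assume that $D_1$ is non-empty. Let $x^0$ be a highest point of $K$. Let $x^1$ be the point of $K$ with a given normal in $D_1$, chosen so that this normal is neither a normal at $x^0$ nor orthogonal to the vertical axis. Fix a small $\rho>0$, and call $N$ the closed $\rho$-neighborhood of $\{x^0,x^1\}$. Replace each $D_i$ by its open subset where $h_N<h_K$. As $h_K$ is strictly convex on $D_i$, the entropy $I_\rho$ of the new model converges to $I$ when $\rho\to0$.

In the interior of $N$, pick a horizontal $n$-dimensional box $F$, with edges along the $z_i$-axes, that is strictly higher than $K$ and close to $x^0$. Denote $K'=\conv(K\cup F)$. If $\rho$ is small, the normal cone of $K'$ at $x^1$ is a single ray, which carries no surface area. Hence the convex function
$$
y\mapsto\vol(\conv(K'\cup\{y\}))-\vol(K')
$$
is $o(|y-x^1|)$, and its Lipschitz constant near $x^1$ is as small as we wish. Pick a short vertical segment from $x^1$ to a point $y^1\notin K'$. Fix $v$ strictly between the volumes of $K'$ and $\conv(K'\cup\{y^1\})$. Given a large multiple $V$ of $1/d!$, define $\delta$ by $V=v\delta^{-d-1}$.

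Let $F_0$ and $F_1$ be horizontal boxes with vertices in $L$, where $F_1$ lies one layer above $F_0$. We require that $F_0$ converges to $F$, and $F_1$ to the concentric box of half the size. For $S$ in the family that Lemma \ref{glue} gives for the new model, and for $y\in L$ close to the segment, consider
$$
P(S,y)=\conv\bigl(S\cup(K\cap L)\cup F_0\cup F_1\cup\{y\}\bigr).
$$
The slopes of the facets of $\conv(F_0\cup F_1)$ go to $0$, while the other points stay lower than $F_0$ by a fixed amount. So each vertex $w$ of $F_1$ is a simple vertex of $P(S,y)$. It is incident to $n$ edges of $F_1$, whose lattice lengths we call $k_1,\dots,k_n$, and to an edge that ends at a vertex $w_0$ of $F_0$.

Put $b_i=\lfloor k_i/3\rfloor$ and take integers $1\leq a_i\leq b_i$. Cut off $w$ by the hyperplane through $w_0$ and the points at lattice distance $a_i$ from $w$ on the edges of $F_1$. This leaves an $L$-polytope and removes the volume $a_1\cdots a_n\,\delta^{d+1}/d!$. Cuts at distinct vertices are disjoint. Every integer in $[0,b_1\cdots b_n)$ is a sum $\sum_i t_ib_1\cdots b_{i-1}$ with $0\leq t_i<b_i$, hence a sum of at most $n$ such products. As $F_1$ has $2^n$ vertices, we can remove any multiple of $\delta^{d+1}/d!$ up to $c_F\ell_d$, where $c_F>0$ depends only on $F$.

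Now move $y$ along a vertical line of $L$, from near $x^1$ to near $y^1$. The volume of $P(S,y)$ is convex in $y$ and converges to that of $\conv(K'\cup\{y\})$, uniformly in $S$ and $y$. It thus goes from below $v$ to above $v$ and, if the segment was chosen short enough, each step changes it by at most $c_F\ell_d$. Stop as soon as it is at least $v$, and cut off the excess.

The resulting polytope has volume exactly $V$ relative to $L$. It is of the form $\conv(S\cup T)$ with $T\subset K\cup N$. By Lemma \ref{glue} and (\ref{mult}), $s\geq(1+\theta)^{-n}I_\rho v^{-\alpha}$. Letting $\rho\to0$ completes the proof.
\end{proof}

For any $A$ with eigenvalues at least $\kappa$, the convex hull of the points $(Ap,-p\cdot Ap/2)$, where $p\in[-1,1]^n$, has support function $p\cdot Ap/2$ on the whole chart. By Theorem \ref{lower}, $\sigma_A$ is therefore integrable on each chart.

\section{Cutting polytopes into patches}\label{S6}

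It remains to show that models account for all the polytopes. We first prove, by an energy increment argument, that a support function is almost quadratic in most places at some bounded multiple of the scale $\delta$.

\begin{lem}\label{regular}
For every $\eta>0$, there is $b\geq1$ with the following property. For all $\eps_1>0$ and $R_0$, there is $R_1$ such that, for every small enough $\delta$ and every convex body $P\subset B$, some integer $R\in[R_0,R_1]$ satisfies the following. For all $p\in[-1,1]^n$ outside a set of measure $\eta$, the function $h_P$ is within $\eps_1R^2\delta^2$ on $p+\delta C_{3R}$ of a quadratic polynomial whose Hessian has eigenvalues in $[0,b]$.
\end{lem}
\begin{proof}
The Hessian of $h_P$ is a measure with positive semidefinite values, of mass $O(1)$ on $[-3,3]^n$. Take large integers $t\geq R_0$ and $m$. For $0\leq k\leq m$, consider nested grids of mesh $\delta t^{2k}$. Let $A_k(p)$ be the mean of the Hessian on the half-open cube of the $k$-th grid that contains $p$. We integrate over the cubes of the coarsest grid that meet $[-2,2]^n$.

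Denote $\Psi(A)=(1+|A|^2)^{1/2}$. By Jensen's inequality, the integrals $\int\Psi(A_k)$ are non-increasing in $k$, and they are $O(1)$. So, for some $k<m$,
$$
\int\bigl[\Psi(A_k)-\Psi(A_{k+1})-\nabla\Psi(A_{k+1})\cdot(A_k-A_{k+1})\bigr]=O(1/m),
$$
because the linear term integrates to $0$. By Markov's inequality, there is a $b$ depending only on $\eta$ such that $|A_{k+1}|\leq b$ outside a set of measure $\eta/3$. Where this holds, the integrand is at least $c_b\min(x,x^2)$ with $x=|A_k-A_{k+1}|$. The integral of $x$ over that region is thus $O_b(m^{-1/2})$.

Put $R=t^{2k+1}$ and $R_1=t^{2m}$. If $t$ and $m$ are large, the following hold for $p$ outside a set of measure $\eta$. The function $A_{k+1}$ is equal on $p+\delta C_{5R}$ to a constant $A$ with $|A|\leq b$, and the mean of $|A_k-A|$ on this cube is at most $m^{-1/4}$.

We claim that every such $p$ has the desired property when $t$ and $m$ are large enough. Otherwise, take counterexamples with $t,m\to\infty$ and with $A$ convergent, and consider the convex functions $q\mapsto(R\delta)^{-2}h_P(p+R\delta q)$. Their Hessians converge, as distributions in the interior of $C_5$, to the limit of $A$. After subtracting affine functions, they converge as distributions to a quadratic polynomial. By convexity, the convergence is uniform on $C_3$, a contradiction.
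\end{proof}

We are now in a position to prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main3}]
Let $s^+=\limsup V^{-\alpha}\log Z(V)$. Since $Z^=(V)\leq Z(V)$ and $Z$ is non-decreasing, it suffices to show that $s^+\leq s$. We can assume that $s^+>0$. By Lemmas \ref{normal} and \ref{thin}, there is a sequence of lattices of some type $G$ such that $\liminf\delta^n\log Z[L]\geq s^+$.

\smallskip
\emph{The parameters.} Fix $\zeta\in(0,1/2)$. Take $\eta<\zeta$ small enough for the use of Lemmas \ref{few} and \ref{small} below, and let $b$ be given by Lemma \ref{regular}. Take $\kappa$ small compared to $\eta b^{1-n}$, then $\eps$ such that $\theta\leq\zeta$, and put $\eps_1=\min(\eps/16,\kappa^2/b)$. Let $\mathcal A$ be a finite net in the symmetric matrices with eigenvalues in $[\kappa,b]$. We take it so fine that every quadratic form with such a Hessian is within $\eps/16$ on $C_2$ of one with Hessian in $\mathcal A$.

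For $A\in\mathcal A$, the function $\sigma_A$ is integrable. On each chart, choose continuous functions $\tau_A\geq0$ such that $\sum_A\|\tau_A-\sigma_A\|_1\leq\eta^2$. By the definition of $\sigma_A$, if $R_0$ is large, then all the pairs $(p,X)$ outside a set of measure $2\eta$ satisfy
$$
\log^+W_A(X,R+1,\eps/2)\leq(\tau_A(p)+2\eta)|C_R|
$$
for every $A\in\mathcal A$ and $R\geq R_0$. We also take $R_0$ so large that Lemma \ref{stable} applies to $\eps/4$ and $\eps/2$, and that $R_0^{-n}\log(\#\mathcal A+1)\leq\zeta$. Let $R_1$ be given by Lemma \ref{regular}.

By Lemma \ref{stable} and Theorem \ref{equi}, for each integer $R\in[R_0,R_1]$ and for small $\delta$,
\begin{equation}\label{typical}
\log^+W_A(L_p,R,\eps/4)\leq(\tau_A(p)+3\eta)|C_R|\quad\mbox{for all }A\in\mathcal A,
\end{equation}
except for $p$ in a set of measure $3\eta$. For each chart and each such $R$, tile $\R^n$ by \emph{cells} $p+\delta C_R$. By averaging, we can translate the tiling so that the cells within the chart whose center violates (\ref{typical}) have total measure at most $3\eta$. These tilings do not depend on any polytope.

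\smallskip
\emph{The cutting.} Consider $P\in\mathcal P(L)$. In each chart, take the tiling for the radius $R$ given by Lemma \ref{regular}, and put $r=R\delta$. Call a cell \emph{regular} if it lies in the interior of the chart, its center $p$ satisfies (\ref{typical}), and it contains a point that is not exceptional in Lemma \ref{regular}. The rest of the chart has a $\delta$-neighborhood of measure $O(\eta)$. For a regular cell, $h_P$ is within $\eps_1r^2$ on $p+C_{2r}$ of a quadratic polynomial $Q$. Call the cell \emph{flat} if the Hessian of $Q$ has an eigenvalue less than $\kappa$, and \emph{curved} otherwise.

On a regular cell, difference quotients with step $r\sqrt{\eps_1/b}$ show that the subgradients of $h_P$ are within $O(\sqrt{b\eps_1}\,r)=O(\kappa r)$ of $\nabla Q$. For a flat cell, these subgradients therefore fill a set of measure $O(\kappa b^{n-1}r^n)$. This set contains the projections along $e_d$ of the facets whose normal is in the cell. Hence the facets whose normal is in a flat cell have total area at most $\eta$. By Lemma \ref{small} and the choice of $\eta$, Lemma \ref{few} applies with parameter $\zeta$ to the family of all the facets whose normal is in no curved cell.

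For a curved cell, we can modify $Q$ so that its Hessian $A$ belongs to $\mathcal A$ and
\begin{equation}\label{close}
|h_P-Q|\leq\eps r^2/8\quad\mbox{on }p+C_{2r}.
\end{equation}
Let $x$ be a vertex of $P$ that attains $h_P$ at a point $p^0$ of the cell. The function $Q+\eps r^2/8-x$ is non-negative on $p+C_{2r}$, and at most $\eps r^2/4$ at $p^0$. If it were negative somewhere, then, moving from $p^0$ by $r/2$ towards that point, we would find a value less than $\eps r^2/4-\kappa r^2/8<0$. So it is non-negative everywhere. Hence these vertices form a patch in $L_p$ with parameters $A$, $R$, and $\eps/4$. Its trace determines the area vectors of the facets of $P$ whose normal is in the cell.

\smallskip
\emph{The count.} The \emph{pattern} of $P$ consists of the radii $R$, the set of the curved cells, and their matrices $A$. By the choice of $R_0$, there are at most $\exp(O(\zeta)\delta^{-n})$ patterns. Consider one that contributes the most to $Z[L]$, and denote by $E_i$ its curved cells, by $p_i$ their centers, and by $A_i$ their matrices.

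A polytope with this pattern is determined, up to $\delta^{-O(1)}$ translations, by its traces and the area vectors of its remaining facets. Each of its vertices lies in a patch or in one of these remaining facets. By Lemma \ref{few} and (\ref{typical}),
\begin{equation}\label{count}
\delta^n\log Z[L]\leq\sum_i\tau_{A_i}(p_i)|E_i|+O(\zeta).
\end{equation}

\emph{The model.} Take a polytope $P$ with this pattern, and polynomials $Q_i$ as in (\ref{close}). Let $D_i$ be the interior of $E_i$, shrunk about $p_i$ by the factor $1-\theta$. Consider the affine functions tangent to $Q_i+\eps r^2/4$ at the points of $D_i$, viewed as points of $\R^d$. Let $K$ be the closed convex hull of $P$ and of all these points, for all $i$.

Each of these functions exceeds $h_P$ at its point of tangency. On the boundary of $E_i$, it is at most $Q_i+\eps r^2/4-\kappa\theta^2r^2/2$, which is less than $h_P$. By $(*)$, it exceeds $h_P$ only within $E_i$, and it does so by $O(r^2)$. Therefore $h_K=Q_i+\eps r^2/4$ on $D_i$, and $\vol(K)\leq1+o(1)$. We have obtained a model. By the uniform continuity of the $\tau_A$ and by Theorem \ref{lower}, its entropy $I$ satisfies
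$$
(1-\theta)^n\sum_i\tau_{A_i}(p_i)|E_i|\leq I+O(\eta)\leq(1+\theta)^ns+O(\eta)
$$
for small $\delta$. Together with (\ref{count}), this gives $s^+\leq s+O(\zeta)$, where the implicit constant does not depend on $\zeta$. Letting $\zeta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Call $s(\beta)$ the limit in Theorem \ref{main3}. Theorem \ref{main1} is the case $\beta=0$, and $c_d=s(0)$ is positive by (\ref{known}). For $\beta>0$,
$$
\beta M_d(V)\leq\log Z(V)\leq\beta M_d(V)+\log N_d(V).
$$
All the limit points of $M_d(V)/V^\alpha$ thus lie between $(s(\beta)-c_d)/\beta$ and $s(\beta)/\beta$. As $\beta$ is arbitrarily large, they coincide, and their common value $a_d$ is positive by (\ref{known}).

Finally, deleting a vertex decreases the volume, and this can be done in any polytope other than a simplex. So, for $m\geq d+1$, there is a lattice polytope with exactly $m$ vertices and volume at most $V$ if and only if $M_d(V)\geq m$. The last assertion of Theorem \ref{main2} follows.
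\end{proof}

\section{Discussion and open problems}\label{S7}

Our proof identifies $s(\beta)$ with the supremum of $(1+\theta)^{-n}I/\vol(K)^\alpha$ over all types, all models, and all admissible $\kappa$ and $\eps$. It does not give the values of $c_d$ and $a_d$. It does not tell which types are optimal either. The trivial type includes the dilates of a fixed body, whereas the other types correspond to polytopes of lattice width of order $V^{1/(d+1)}$, such as the extremal polygons of \cite{BT}.

\begin{qtn}
When $d\geq3$, does a typical lattice polytope of volume $V$ have lattice width of order $V^{1/(d+1)}$? Is this the case for the polytopes with $M_d(V)$ vertices?
\end{qtn}

Andrews' bound also holds for the faces of any dimension \cite{BL}. However, Lemma \ref{thin} relies on each vertex lying in a single layer, and it does not carry over to the other faces.

\begin{qtn}
When $d\geq4$, is the largest number of facets of a lattice polytope of volume at most $V$ asymptotic to a constant multiple of $V^\alpha$?
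\end{qtn}

The moves of \cite{DPR} provide a Markov chain for sampling the lattice polytopes in a hypercube. To use them on the classes counted here, one would first have to answer the following.

\begin{qtn}
Do the equivalence classes of volume at most $V$ induce a connected subgraph of the quotient of $\Lambda(d)$? If not, does one connected component contain almost all of them?
\end{qtn}

\end{document}
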